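\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
\newcommand{\inv}{^{-1}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{Moment polytopes and the Peterson variety of a $G$-variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum cohomology, mirror symmetry, moment polytopes}
\subjclass[2020]{14N35, 53D20, 20G20, 14G22, 15A42}

\begin{abstract}
Let a connected reductive group $G$ act on a smooth projective variety $X$. Seidel elements map the spectrum of the equivariant quantum cohomology of $X$ to the Langlands dual group over the Novikov field. We prove that the Cartan projection of the image is exactly the Kirwan polytope of $X$, and that its multiplicities are given by the orbifold cohomology of the symplectic quotients. It follows that every branching cone is the tropicalization of an explicit map between regular centralizers. In particular, the eigenvalues of a Hermitian operator and of its partial traces obey the same constraints as the elementary divisors of a polynomial and of two resultants.
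\end{abstract}
\maketitle

\section{Introduction}

Peterson \cite{Pet} found that the quantum cohomology rings of all the flag varieties $G/P$ can be read off from one variety attached to the Langlands dual group $G^\vee$. Rietsch \cite{Rie} explained this by mirror symmetry. Her critical loci lie in the family of stabilizers
\[
J=\{(b,h)\in B^\vee_-\times\h\ |\ b\cdot(F-h)=F-h\},
\]
where $F$ is principal nilpotent. The Bruhat cell containing $b$ records $P$, and the torus factor of $b$ in that cell records the quantum parameters. The mirror conjecture of \cite{Rie} has since been proved, as a statement on $D$-modules, by Chow \cite{Chow}.

Teleman \cite{Tel} proposed that this picture is not special to flag varieties. Every compact Hamiltonian manifold $X$ should define a subvariety of $J$, and its intersections with Rietsch's critical loci should decompose $X$ into flag varieties. Symplectic geometry already has a list of the flag varieties occurring in $X$. They are the coadjoint orbits in the image of the moment map, and they form the Kirwan polytope $\Delta(X)$ \cite{Kir2}. In this paper we show that the mirror side produces the same list.

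Let $X$ be any smooth projective $G$-variety. We use three objects.
\begin{enumerate}
\item The spectrum $\Y_X$ of $qH^*_T(X)$ over the Novikov field $\Lambda$, with bounded equivariant parameters.
\item A map $b:\Y_X\to J$, determined by the Seidel elements.
\item The Cartan projection $\kappa$ from $G^\vee(\Lambda)$ to the dominant chamber. For $GL_k$ it records elementary divisors.
\end{enumerate}
Our main result, Theorem~\ref{t:main}, is the equality
\begin{equation}\label{e:intro}
\kappa(b(\Y_X))=\Delta(X).
\end{equation}
The theorem also counts the points lying over a regular value, in terms of the orbifold cohomology of the symplectic quotient. We do not assume that $X$ is Fano, and \eqref{e:intro} needs no hypothesis on stabilizers.

One consequence makes no mention of quantum cohomology. A homomorphism $G\to\hat G$ does not in general induce a homomorphism of dual groups, but it does induce a map $\pi$ between the stabilizer families. Theorem~\ref{t:branch} says that the branching cone of $G\to\hat G$ is the set of pairs $(\kappa(\hat b),\kappa(\pi(\hat b)))$. These cones have been described by inequalities in \cite{BS,Res}; here we obtain a parametrization. For the diagonal embedding, eigenvalues of sums are known to match elementary divisors of products \cite{Ful,KLM}, and we find that commuting factors suffice. For the tensor product map we obtain a description of the same kind for the quantum marginal problem \cite{Kly}, see Corollary~\ref{c:marginal}.

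The map $b$ is not new. By \cite{BFM} it amounts to an action of the homology of the affine Grassmannian, and such actions were constructed in \cite{GMP,CCL}. We include a short direct construction. The leading term of a Seidel element was related to the extrema of the moment map by McDuff and Tolman \cite{MT}. Such estimates only see the convex hull of $W\cdot\Delta(X)$, which loses the inner faces of $\Delta(X)$. Our count of points is a numerical form of Teleman's prediction that the fibers compute quantum cohomology of quotients. For Fano quotients this prediction is the subject of \cite{PT}, and a $D$-module version is conjectured in \cite{Iri2}. We determine the lengths of the fibers, and make no claim about their ring structure.

The proof uses no Gromov--Witten invariants of the quotients. We isolate three properties of quantum cohomology which are inherited by fixed loci, and argue by induction on the rank. The points of a fiber can appear or disappear only where the equivariant parameter reaches absolute value one. We compute the change by taking the norm of a unit on a curve, and compare it with the classical wall-crossing of \cite{GS}.

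\section{Background and notation}

\subsection{}
Let $G$ be a connected complex reductive group of rank $n$, with maximal torus $T$, Weyl group $W$ and compact forms $T_c\subset G_c$. Write $\h$ for the Lie algebra of $T$ and $X_*$ for its cocharacter lattice. Fix simple roots $\alpha_i$, $i\in I\subseteq\{1,\dots,n\}$, and let $\rho$ be half the sum of the positive roots. Choose a basis $\xi_1,\dots,\xi_n\in X_*$ of $\h$ such that $\xi_i$ is a positive multiple of the $i$-th fundamental coweight for $i\in I$, and is central otherwise. We write $\nu\le\nu'$ if $\nu'-\nu$ is a nonnegative real combination of simple roots.

The dual group $G^\vee$ has opposite Borel subgroups $B^\vee_\pm=T^\vee U^\vee_\pm$, and $X_*$ is the character lattice of $T^\vee$. Fix an invariant form on $\mathfrak g^\vee$ which is rational and positive definite on the characters of $T$. It turns the element $F-h$ of \cite{Rie} into
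\[
x_h=f-h\in\mathfrak b^\vee_-,
\]
where $f$ is a sum of negative simple root vectors, one for each $i\in I$. Each $x_h$ is regular \cite{Kos}. A regular element of $-h+\mathfrak u^\vee_-$ has an open $B^\vee_-$-orbit in this affine space. Hence $(g,h)\mapsto g\cdot x_h$ is a submersion $B^\vee_-\times\h\to\mathfrak b^\vee_-$. It follows that
\[
J=\{(b,h)\in B_-^\vee\times\h\ |\ b\cdot x_h=x_h\}
\]
is smooth over $\h$. Its general fiber is a torus, so $J$ is irreducible of dimension $2n$. Viewing $2\rho$ as a cocharacter of $T^\vee$, and choosing a square root of $\epsilon$, we have
\begin{equation}\label{e:scale}
x_{\epsilon h}=\epsilon\,\rho(\epsilon)\cdot x_h .
\end{equation}

For dominant $\xi\in X_*$ let $V(\xi)$ be the irreducible $G^\vee$-module, with highest weight vector $v^+$ and lowest weight vector $v^-=\dot w_0\inv\cdot v^+$. Let $\pair{v}{v^-}$ be the coefficient of $v^-$ in $v$, and put
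\[
\tau_\xi(b)=\pair{b\cdot v^+}{v^-}.
\]
Then $\tau_{\xi+\xi'}=\tau_\xi\tau_{\xi'}$. Where these functions are all nonzero they define $q(b)\in T^\vee$ by $\xi(q(b))=\tau_\xi(b)$, and we put $q_\eta=\eta(q)$ for $\eta\in X_*$. The fiber $q\inv(t)\subset B^\vee_-$ is the mirror $Z_B^{w_0(t)}$ of $G/B$ from \cite{Rie}. Conjugating $b$ by $\rho(\epsilon)$ multiplies $\tau_\xi$ by $\epsilon^{-\pair{2\rho}{\xi}}$.

\subsection{}\label{s:flats}
Let $(X,\omega)$ be a compact connected Hamiltonian $G_c$-manifold with moment map $\Phi$. Its Kirwan polytope $\Delta(X)$ is the set of dominant $\mu\in\h_\R^*$ in $\Phi(X)$. Our sign convention is that near a $T_c$-fixed point $p$ with tangent weights $\beta$, the $T_c$-moment map is $\Phi(p)-\frac12\sum|z_\beta|^2\beta$. If $\mu$ is strictly dominant and a regular value of $\Phi$, set
\[
r(\mu)=\sum_{s\in T_c}\dim H^{ev}\big(\Phi\inv(\mu)^s/T_c\big).
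\]
This is the dimension of the even cohomology of the inertia orbifold of the symplectic quotient. It is positive exactly when $\mu\in\Delta(X)$, and is unchanged by small variations of $\mu,\omega$ and $\Phi$.

Fix a finite $W$-stable set $\Sigma$ of nonzero characters which spans $\h^*$ and contains the roots and the nonzero tangent weights at fixed points. A {\it flat} is an intersection $\fa\subseteq\h$ of kernels of elements of $\Sigma$. The stabilizer in $\h$ of any point of $X$ is a flat. Let $D_\fa$ be the product of the elements of $\Sigma$ which are nonzero on $\fa$, and call $h\in\fa$ {\it generic} if $D_\fa(h)\ne0$. The module $H_T^{ev}(X)$ is free over $\C[\h]$, and
\[
H^{ev}_T(X)[D_\fa\inv]=\prod_F H_T^{ev}(F)[D_\fa\inv],
\]
where $F$, from now on, runs over the components of $X^\fa$. So the points of $\Spec H_T^{ev}(X)$ over a generic $h\in\fa$ correspond to these components.

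On $F$ the restriction of $\Phi$ to $\fa$ is a constant $\Phi_F$. For $\fa\neq0$ we call $\{\mu\ |\ \mu|_\fa=\Phi_F\}$ a {\it wall}. There are finitely many walls, $W$ permutes them, and they contain all critical values of $\Phi$ in $\h_\R^*$.

\subsection{}
Let $\Lambda$ be the field of series $\sum c_i\varpi^{a_i}$, with $c_i\in\C$ and real $a_i\to\infty$. It is algebraically closed, and complete for the absolute value with $|\varpi^a|=e^{-a}$. Let $\Lambda_0$ be its valuation ring. A bar denotes reduction to the residue field $\C$. For $t\in T^\vee(\Lambda)$ define $\log|t|\in\h_\R^*$ by $\eta\mapsto\log|\eta(t)|$.

Any $b\in G^\vee(\Lambda)$ lies in a double coset $G^\vee(\Lambda_0)\,t\,G^\vee(\Lambda_0)$ with $\log|t|$ dominant. Its {\it Cartan projection} is $\kappa(b)=\log|t|$. Equivalently,
\[
\pair{\kappa(b)}{\xi}=\log\|b\|_\xi\qquad\text{for dominant $\xi$,}
\]
where $\|b\|_\xi$ is the largest absolute value of a matrix entry of $b$ on $V(\xi)$.

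For $\Lambda$-valued functions we write $u\sim u'$ if $|u/u'|=1$ and the reduction of $u/u'$ takes only finitely many values. Points of affinoid spaces are always $\Lambda$-points. We use the following standard facts \cite{BGR,Ber}.

\begin{itemize}
\item[(A1)] For functions $u_1,\dots,u_k$ on an affinoid, the set of tuples $(|u_j(x)|)_j$ is compact. Indeed the Berkovich spectrum is compact, and each tuple it gives is attained at a $\Lambda$-point because $|\Lambda^*|=\R_{>0}$.
\item[(A2)] A map of affinoids is finite if and only if its reduction is finite \cite[6.3.5]{BGR}. In particular, if $\U$ is finite over the product of $\mathcal V$ and a unit polydisc, and the polydisc coordinates have absolute value less than $1$ on $\U$, then $\U$ is finite over $\mathcal V$.
\item[(A3)] Let $\U$ be Cohen--Macaulay of pure dimension $k$. A finite map from $\U$ to a smooth connected affinoid of dimension $k$ is flat. So all its fibers have the same length, the degree.
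\item[(A4)] For such $\U$, let $u,u'$ be maps to the product of $k$ unit circles, with $u_j\sim u'_j$. If $u$ is finite then $u'$ is finite of the same degree.
\end{itemize}
To see (A4), pass to a connected component and multiply by constants so that $|u_j-u_j'|<1$. Then apply (A2) and (A3) to $(u+s(u'-u),s)$, with $s$ in the unit disc.

\section{Equivariant quantum cohomology and Seidel elements}

\subsection{}
Let $\Lambda\langle\h\rangle$ be the Tate algebra of the polydisc $\h(\Lambda_0)$. Suppose we are given a commutative $\Lambda_0\langle\h\rangle$-algebra $\A_0$ with the following property.
\begin{itemize}
\item[(M1)] $\A_0$ is finite and free, and its reduction is the $\C[\h]$-algebra $H^{ev}_T(X)$.
\end{itemize}
Put $\A=\A_0\otimes\Lambda$ and $\Y=\operatorname{Sp}\A$. This affinoid is Cohen--Macaulay of pure dimension $n$. A point $x\in\Y$ reduces to a point of $\Spec H_T^{ev}(X)$. So it determines an element $\bar h\in\h$, a flat $\fa$ in which $\bar h$ is generic, and a component $F$ of $X^\fa$. We say that $x$ {\it has type} $(\fa,F)$.

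\begin{defn}
A {\it model} of $(X,\omega,\Phi)$ is such an algebra together with a homomorphism $S:X_*\to\A^*$, $\eta\mapsto S_\eta$, which satisfies two conditions.
\begin{itemize}
\item[(M2)] At the points of type $(\h,F)$ with $\bar h$ in some dense open subset of $\h$,
\[
S_\eta\sim\varpi^{-\pair{\Phi_F}{\eta}}\prod_\beta\beta(h)^{\pair\beta\eta}.
\]
The product is over the normal weights of $F$, with multiplicities.
\item[(M3)] $S_{\alpha^\vee}-1\in\alpha\A$ for every root $\alpha$.
\end{itemize}
\end{defn}

\subsection{}\label{s:seidel}
Now let $X$ be a smooth projective $G$-variety, with an invariant K\"ahler form $\omega$ and moment map $\Phi$. These give an equivariant class, also called $\omega$. We count a curve class $\sigma$ with weight $\varpi^{\omega(\sigma)}$. The small quantum product makes
\[
H_T^{ev}(X)\otimes_{\C[\h]}\Lambda_0\langle\h\rangle
\]
into an algebra satisfying (M1). We denote the associated affinoid by $\Y_X$.

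A cocharacter $\eta$ defines a bundle over $\mathbb P^1$ with fiber $X$. We orient it so that the constant section at a fixed component $F$ has area $-\pair{\Phi_F}\eta$. The Seidel element $S_\eta$ is the weighted sum, over section classes, of the equivariant virtual classes of sections evaluated in one fiber \cite{Sei}. We need the following results on shift operators, for which see \cite[Section~3]{Iri1}, especially Theorem~3.14 and its corollaries.

In this normalization $S_0=1$ and $S_{\eta+\eta'}=S_\eta S_{\eta'}$. Quantum multiplication by $S_\eta$ is the value at $z=0$ of a matrix $\mathbb S_\eta(h,z)$, whose coefficients as a series in $\varpi$ are polynomial in $(h,z)$. It factors as
\begin{equation}\label{e:shift}
\mathbb S_\eta(h,z)=M(h,z)\inv\,E_\eta(h,z)\,M(h-z\eta,z).
\end{equation}
Here $M$ is the identity plus terms of positive order in $\varpi$, with coefficients rational in $(h,z)$. The operator $E_\eta$ acts on the localized cohomology of each fixed component $F$ as $\varpi^{-\pair{\Phi_F}\eta}$ times a class rational in $(h,z)$. At $z=0$ that class is $\prod_\beta e_T(N_\beta)^{\pair\beta\eta}$, where the $N_\beta$ are the weight summands of the normal bundle.

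\begin{prop}\label{p:model}
Quantum cohomology, with its Seidel elements, is a model of $X$. The same holds if the weights $\varpi^{\omega(\sigma)}$ are multiplied by a homomorphism $H_2^G(X,\Z)\to\Lambda_0^*$.
\end{prop}

\begin{proof}
Let $x$ have type $(\h,F)$. Take $\gamma\in H_T^{ev}(X)$ whose values $\gamma_{F'}(\bar h)$ at all the fixed components $F'$ are nonzero, and let $\Gamma$ be quantum multiplication by $\gamma$. By \eqref{e:shift}, the matrix $\Gamma\mathbb S_\eta$ is conjugate to $\gamma E_\eta(1+N)$, with $N$ of positive order. Expand its characteristic polynomial in principal minors. It agrees with that of $\gamma E_\eta$, up to terms strictly above the Newton polygon.

This is a set of identities between the coefficients of powers of $\varpi$, so we may put $z=0$ and $h=h(x)$. We find that $\gamma(x)S_\eta(x)$ has leading term
\[
\gamma_{F'}(\bar h)\,\varpi^{-\pair{\Phi_{F'}}\eta}\prod_\beta\beta(\bar h)^{\pair\beta\eta}
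\]
for some $F'$, with $\beta$ running over its normal weights. Choosing $\gamma_F(\bar h)=1$ and the other values general forces $F'=F$. This proves (M2).

The bundle defined by $\alpha^\vee$ is associated, through the root homomorphism $SL_2\to G$, to $\mathcal O(1)\oplus\mathcal O(-1)$. It therefore deforms to the trivial bundle. The class $\omega$ extends over the deformation. So does the fiberwise action of $(\ker\alpha)^\circ$, since this torus commutes with $SL_2$. By deformation invariance $S_{\alpha^\vee}=S_0=1$ on $\alpha=0$, which is (M3).

Multiplying the weights by units changes only the constants in (M2).
\end{proof}

\section{A Peterson variety for $X$}

\subsection{}
We regard $S$ as a point of $T^\vee(\A)$, and lift it to $J$. The next lemma is a form of the description of $J$ as an affine blow-up in \cite{BFM}.

\begin{lem}\label{l:b}
Let $\A$ be a flat $\C[\h]$-algebra and let $S\in T^\vee(\A)$ satisfy (M3). There is a unique $b\in S\,U^\vee_-(\A)$ with $b\cdot x_h=x_h$.
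\end{lem}

\begin{proof}
Let $R$ be a localization of $\C[\h]$. Conjugating by root subgroups in order of increasing height, we can remove from $x_h$ every component whose root is invertible in $R$. If all roots are invertible we are left with $-h$. This gives existence and uniqueness over $\A\otimes R$.

If $R$ is the local ring of the hyperplane $\alpha=0$, we are left with $-h+cf_\alpha$, where $f_\alpha$ is a root vector and $c\in R$. This is fixed by
\[
S\exp\big(c\,(1-S_{\alpha^\vee})\,\alpha^\vee(h)\inv f_\alpha\big).
\]
Since $\alpha^\vee(h)$ is a nonzero multiple of $\alpha(h)$, this element is defined over $\A\otimes R$ by (M3). Finally $\C[\h]$ is the intersection of these local rings with the ring obtained by inverting the roots, and flat base change preserves finite intersections.
\end{proof}

\subsection{}
Every model thus has a map $(b,h):\Y\to J$. We write $\kappa,\tau_\xi$ and $q$ also for their compositions with $b$.

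\begin{thm}\label{t:main}
Let $X$ be a smooth projective $G$-variety and $\Y=\Y_X$. More generally, let $\Y$ come from any model of a compact connected Hamiltonian $G_c$-manifold $X$.
\begin{enumerate}
\item The set $\kappa(\Y)$ is the Kirwan polytope $\Delta(X)$.
\item Let $t\in T^\vee(\Lambda)$, and suppose that $\mu=\log|t|$ is strictly dominant and a regular value of $\Phi$. Then the fiber $q\inv(t)\subset\Y$ is finite, of length $|W|\,r(\mu)$.
\end{enumerate}
\end{thm}

The factor $|W|$ appears because we work equivariantly for $T$ and not for $G$.

As an example let $G=SL_2$ act on $\mathbb P(\C^2\oplus\C)$. Then $\Y_X$ is the curve $u(u^2-h^2)=\varpi$, with $|h|\le1$, and $S_{\alpha^\vee}=(u+h)/(u-h)$. Up to a constant, $\tau_{\alpha^\vee}=(S_{\alpha^\vee}-1)^2/(4h^2S_{\alpha^\vee})=u/\varpi$. The numbers $\log|u/\varpi|$ fill the moment interval $[0,1]$, and each fiber over its interior has length two.

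\section{Proof of Theorem~\ref{t:main}}

\subsection{}
We begin by comparing $\kappa$ with the functions $\tau_\xi$. Call a vector {\it extremal} if it spans a $G^\vee$-translate of the highest weight line.

\begin{lem}\label{l:eigen}
Let $h\in\h$. An extremal eigenvector $v\in V(\xi)$ of $x_h$ satisfies $\pair v{v^-}\ne0$. An extremal eigenvector in $V(\xi)^*$ is nonzero on $v^+$.
\end{lem}

\begin{proof}
By \eqref{e:scale}, $\rho(\epsilon)\cdot v$ is an eigenvector of $x_{\epsilon h}$. As $\epsilon\to0$ its line tends to that of the component of $v$ of lowest $\rho$-degree. The limit is extremal and stable under $f$. Since $f$ lies in only one parabolic subalgebra of each type, the limit is $\C v^-$. The second claim is the first one for $V(\xi)^*$.
\end{proof}

For dominant $\mu$ let $I_\mu=\{i\in I\ |\ \pair\mu{\alpha_i^\vee}=0\}$. Let $\rho_\mu$ be half the sum of the positive roots orthogonal to $\mu$. Then $\mu_\epsilon=\mu+\epsilon\rho_\mu$ is strictly dominant for small $\epsilon>0$.

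\begin{lem}\label{l:tau}
Let $(b,h)\in J(\Lambda)$ with $h\in\h(\Lambda_0)$.
\begin{enumerate}
\item We have $\log|\tau_{\xi_i}(b)|\le\pair{\kappa(b)}{\xi_i}$, with equality for $i\notin I_{\kappa(b)}$.
\item If $\log|\tau_{\xi_i}(b)|\le\pair{\mu_\epsilon}{\xi_i}$ for all $i$, with equality for $i\notin I_\mu$, then $\mu\le\kappa(b)\le\mu_\epsilon$.
\end{enumerate}
In particular, for strictly dominant $\mu$ we have $\kappa(b)=\mu$ if and only if $\log|q(b)|=\mu$.
\end{lem}

\begin{proof}
The inequality in (1) is clear. If $i\notin I_{\kappa(b)}$, then $\xi_i$ is the only weight of $V(\xi_i)$ on which $\kappa(b)$ is maximal. So $\varpi^{\pair{\kappa(b)}{\xi_i}}b$ reduces to an operator $v\otimes v'$ of rank one, with $v$ and $v'$ extremal. It commutes with $x_{\bar h}$, and Lemma~\ref{l:eigen} gives equality.

For (2) we use an observation going back to Langlands. Let $\nu,\nu'$ be dominant, with $\nu-\nu'=\sum c_i\alpha_i$ and $c_i\le0$ for $i\notin I_\nu$. Then $\nu\le\nu'$. Indeed $\gamma=\sum_{c_i>0}c_i\alpha_i$ satisfies
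\[
(\gamma,\gamma)\le(\nu-\nu',\gamma)=-(\nu',\gamma)\le0 .
\]
By (1), this applies to the pairs $(\mu,\kappa(b))$ and $(\kappa(b),\mu_\epsilon)$.
\end{proof}

\subsection{}
We next study the points of type $(\fa,F)$. Let $L\supseteq T$ be the centralizer of $\fa$, with the positive roots it inherits from $G$. Lemma~\ref{l:b} applied to $L$ gives $b_L\in L^\vee(\A)$, which fixes $x^L_h=f_L-h$. It defines $\kappa_L$ and $q^L$.

\begin{lem}\label{l:levi}
At a point of type $(\fa,F)$ the following hold.
\begin{enumerate}
\item $\kappa$ is the dominant $W$-conjugate of $\kappa_L$.
\item Suppose $\fa=\C\zeta$ and $\kappa_L=w\mu$, with $\mu$ strictly dominant. Writing $\bar h=\epsilon\zeta$, we have
\[
q_\eta\sim\epsilon^{\pair{2\rho_L}{w\eta}-\pair{2\rho}\eta}\,q^L_{w\eta}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The element $x^L_{\bar h}$ is regular in $\mathfrak g^\vee$, so some $\bar g\in B^\vee_-$ conjugates it to $x_{\bar h}$. By the submersion property, $\bar g$ extends to a formal power series $g$ in $h-\bar h$ with $g\cdot x_h^L=x_h$. On any polydisc of radius less than $1$ about $\bar h$, this series converges and takes values in $B^\vee_-(\Lambda_0)$. There $b=gb_Lg\inv$, by the uniqueness in Lemma~\ref{l:b}. This proves (1).

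In (2) we may take $\eta$ dominant. On $V(\eta)$ the operator $\varpi^{\pair\mu\eta}b_L$ has a reduction of rank one. It is supported on the irreducible $L^\vee$-summand of highest weight $w\eta$, and it commutes with $f_L$. As in Lemma~\ref{l:eigen}, it is a multiple of the matrix unit $E$ taking the highest weight vector of that summand to the lowest. Hence $q_\eta/q^L_{w\eta}$ reduces to $\pair{\bar gE\bar g\inv\cdot v^+}{v^-}$, which is nonzero by Lemma~\ref{l:tau}.

By \eqref{e:scale} we may take $\bar g=\rho(\epsilon)g_1\rho_L(\epsilon)\inv$, with $g_1$ independent of $\epsilon$. This gives the stated power of $\epsilon$.
\end{proof}

\begin{lem}\label{l:flat}
Let $\zeta\in\fa\cap X_*$. At the points of type $(\fa,F)$,
\[
S_\zeta\sim\varpi^{-\pair{\Phi_F}\zeta}\prod_\beta\beta(\bar h)^{\pair\beta\zeta},
\]
where $\beta$ runs over the weights of $\fa$ on the normal bundle of $F$. In particular $\kappa_L|_\fa=\Phi_F$.
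\end{lem}

\begin{proof}
Over the domain $|D_\fa|=1$ we lift idempotents and split $\A_0$ into free factors $\A_F$, reducing to $H_T^{ev}(F)[D_\fa\inv]$. Let $e\in\A_F$ lift the invertible class $\prod e_T(N_\beta)^{\pair\beta\zeta}$, and put $u=\varpi^{\pair{\Phi_F}\zeta}S_\zeta/e$. By (M2) there are $c_1,\dots,c_k\in\C^*$ such that $u'=\prod(u-c_j)$ satisfies $|u'|<1$ whenever $\bar h$ is general in $\h$. So the non-leading coefficients of the characteristic polynomial of $u'$ have Gauss norm less than $1$. Therefore $|u'|<1$ everywhere, and $u\sim1$.

The last claim follows since $\zeta$ is a character of $L^\vee$, with $\zeta(b_L)=S_\zeta$.
\end{proof}

Suppose now that $\fa\ne0$. Let $L'$ be the quotient of $L$ by the torus with Lie algebra $\fa$, and let $T'$ be the image of $T$. Choose a rational projection $\chi:\h\to\fa$ killing the coroots of $L$, and put $\varphi=\Phi_F\circ\chi$. Then $L'_c$ acts on $F$, with moment map $\Phi-\varphi$. Choose also a complement $\h'$ to $\fa$ in $\h$, identified with the Lie algebra of $T'$, and a point $h_0\in\fa(\Lambda_0)$ with generic reduction. For $\delta>0$ let $\Y'$ be the part of $\Y$ of type $(\fa,F)$ over the polydisc
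\[
h=h_0+\varpi^\delta h',\qquad h'\in\h'(\Lambda_0).
\]

\begin{lem}\label{l:local}
For small $\delta$ the space $\Y'$, with coordinate $h'$, comes from a model of the $L'_c$-manifold $(F,\omega_\delta,\Phi_\delta)$, where $(\omega_\delta,\Phi_\delta)\to(\omega|_F,\Phi-\varphi)$ as $\delta\to0$. The maps $\kappa',q'$ of this model satisfy
\[
\kappa_L=\kappa'+\varphi+O(\delta),\qquad q^L_\eta\sim\varpi^{-\pair{\varphi+2\delta\rho_L}\eta}\,q'_\eta .
\]
\end{lem}

\begin{proof}
Take a basis of $H_{T'}^{ev}(F)$ over $\C[\h']$, homogeneous of degrees $2d_i$, and lift it to a basis $\gamma_i$ of $\A_F$. The structure constants agree with those of the cup product up to $O(\varpi^a)$, for some $a>0$. Substitute $h=h_0+\varpi^\delta h'$, and pass to the basis $\varpi^{-\delta d_i}\gamma_i$. By homogeneity the new structure constants are those of the cup product in the variable $h'$, up to $O(\varpi^{a-\delta\dim_\R F})$. This gives (M1).

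By Lemma~\ref{l:flat}, we have $S_\zeta\sim\varpi^{-\pair\varphi\zeta}$ on $\Y'$ for $\zeta\in\fa\cap X_*$. Taking roots with the binomial series, we extend $S|_{\fa\cap X_*}$ to the lattice $\chi(X_*)$. Then $S'_\eta=S_\eta/S_{\chi(\eta)}$ depends only on the image of $\eta$ in the cocharacters of $T'$. It satisfies (M3), since $\chi$ kills the coroots of $L$.

For (M2) consider first the points $x\in\Y$ with $|D_\h|=1$. By Lemma~\ref{l:flat} and (A1) there is $a'>0$ such that each of them has a $T$-fixed component $F_0$ with
\begin{equation}\label{e:near}
|\gamma(x)-\gamma_{F_0}(h)|<|\varpi^{a'}|,\qquad
S_\eta\sim\varpi^{-\pair{\Phi_{F_0}}\eta}\prod_\beta\beta(h)^{\pair\beta\eta}.
\end{equation}
Here $\gamma$ and $\eta$ run over bases of $H_T^{ev}(X)$ and $X_*$, and $\gamma_{F_0}$ is the restriction to a point of $F_0$. For each of the finitely many choices of $F_0$ and of the implied constants, \eqref{e:near} is a finite set of strict inequalities between absolute values. By (A1), the statement therefore remains true for $|D_\h|$ close to $1$.

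For small $\delta$ it thus holds at all points of $\Y'$ with $\bar h'$ general. The first part of \eqref{e:near} shows that $F_0\subseteq F$, and that the point reduces to $F_0$ in the new model. In the second part, the weights normal to $F$ contribute constants. The weights tangent to $F$ have $\beta(h)=\varpi^\delta\beta(h')$. So (M2) holds for the equivariant class $\omega-\varphi-\delta c_1(F)$. We obtain $(\omega_\delta,\Phi_\delta)$ by fixing an equivariant form representing $c_1(F)$.

Finally, let $b'$ be the element attached to $S'$ by Lemma~\ref{l:b}. Uniqueness and \eqref{e:scale} give
\[
b_L=c\,\rho_L(\varpi^\delta)\,b'\,\rho_L(\varpi^\delta)\inv,
\]
where $c$ is the central element with $\eta(c)=S_{\chi(\eta)}$. Both formulas follow.
\end{proof}

\subsection{}\label{s:wall}
Let $\mu_0$ be strictly dominant, and suppose that the only wall through it is a hyperplane. Let $\xi\in X_*$ be a primitive normal vector, and choose a character $\theta$ with $\pair\theta\xi=1$. Put $\mu_\pm=\mu_0\pm a\theta$, for small $a>0$.

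Let $\mathcal F$ be the set of components $F$ of $X^\xi$ with $\pair{\Phi_F}\xi=\pair{\mu_0}\xi$. For such $F$, the point $\mu_0-\varphi$ is a regular value for the action of $L'_c$. Let $r_F$ be the value of $r$ there, and set
\[
m_F=\sum_\beta\pair\beta\xi-\pair{2\rho}\xi,
\]
the sum being over the normal weights of $F$. The following is a consequence of the Morse theory of \cite{Kir1,GS}.

\begin{lem}\label{l:classical}
We have $r(\mu_-)-r(\mu_+)=\sum_{F\in\mathcal F}m_Fr_F$.
\end{lem}

\begin{proof}
The preimage $Y$ of the open chamber under $\Phi$ is a Hamiltonian $T_c$-manifold. The weights of its normal bundle in $X$ are the positive roots. So $m_F$ is the sum of the $\xi$-weights normal to $F\cap Y$ in $Y$.

The preimage $N$ of $[\mu_-,\mu_+]$ is a compact manifold with boundary. For $s\in T_c$, the function $\pair\Phi\xi$ is Morse--Bott on $N^s$, with critical set $\bigsqcup_F(F\cap\Phi\inv(\mu_0))^s$. A critical component $C$ has index $2n_+$ and coindex $2n_-$, where $n_\pm$ count its positive and negative normal $\xi$-weights. The function and its negative are both equivariantly perfect, because the normal Euler classes are not zero divisors. Computing the equivariant Poincar\'e series of $N^s$ from each end gives
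\[
P_u\big(\Phi\inv(\mu_-)^s/T_c\big)-P_u\big(\Phi\inv(\mu_+)^s/T_c\big)
=\sum_C\frac{u^{2n_-}-u^{2n_+}}{1-u^2}\,P_u(C/T_c).
\]
Take the even part and put $u=1$. The right side becomes $\sum_C(n_+-n_-)\dim H^{ev}(C/T_c)$.

Now let $s$ run through one coset of the circle $\xi(S^1)$. The components $C$ do not change. A normal weight line in $Y$ with $\xi$-weight $k$ is fixed by exactly $|k|$ elements of the coset. So the numbers $n_+-n_-$ add up to $m_F$. Summing over the cosets proves the lemma.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{t:main}]
We prove both parts, for all models, by induction on $n$. If $n=0$ then $\Y$ has length $\dim H^{ev}(X)>0$, as required. Let $n>0$.

\vskip.2cm
\noindent{\bf The boundary.}
Let $\partial\Y$ be the set of points with $\bar h\ne0$. By (A1), the sets $\kappa(\Y)$ and $\kappa(\partial\Y)$ are compact. We claim that
\begin{equation}\label{e:boundary}
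\kappa(\partial\Y)=\{\text{dominant critical values of }\Phi\}.
\end{equation}
A point of $\partial\Y$ has type $(\fa,F)$ with $\fa\ne0$. For suitable $h_0$ it lies in the space $\Y'$ of Lemma~\ref{l:local}, for all small $\delta$. By induction $\kappa'\in\Phi_\delta(F)$. Letting $\delta\to0$ gives $\kappa_L\in\Phi(F)$. So $\kappa$ is a critical value, by Lemma~\ref{l:levi}.

Conversely let $\mu=\Phi(p)$ be dominant, where $p$ has infinite stabilizer. Moving $p$ by the stabilizer of $\mu$, we may assume that it lies in a component $F$ of $X^\fa$ for some flat $\fa\neq0$. By induction, the spaces $\Y'$ contain points whose Cartan projections $\kappa$ tend to $\mu$ as $\delta\to0$. This proves \eqref{e:boundary}.

Let $\mu$ be a strictly dominant regular value. By \eqref{e:boundary} and Lemma~\ref{l:tau}, we have $\bar h=0$ wherever $\log|q|$ lies in a small box about $\mu$. By (A2) and (A3), $q$ is finite and flat over the corresponding product of annuli. Let $d(\mu)$ be its degree. It is locally constant in $\mu$.

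\vskip.2cm
\noindent{\bf A curve across a wall.}
In the situation of Section~\ref{s:wall}, put $u=\varpi^{\pair{\mu_0}\xi}q_\xi$. Define an affinoid $\mathcal C\subset\Y$ by
\[
q_\eta=\varpi^{-\pair{\mu_0}\eta}\ \text{ for }\eta\in X_*\cap\theta^\perp,\qquad e^{-a}\le|u|\le e^a .
\]
On $\mathcal C$ we have $\kappa=\mu_0+\theta\log|u|$. Set $u_\pm=\varpi^au^{\pm1}$. Then $\mathcal C$ is finite over the unit polydisc with coordinates $(h,u_+,u_-)$.

By Lemmas~\ref{l:levi} and~\ref{l:flat}, a point of $\mathcal C\cap\partial\Y$ has $\kappa$ on a wall, so $\kappa=\mu_0$. More precisely, it has type $(\C w\xi,wF)$ with $F\in\mathcal F$, and its Cartan projection for the centralizer of $w\xi$ is $w\mu_0$. Here $w$ keeps positive the positive roots of the centralizer $L$ of $\xi$. There are $|W|/|W_L|$ such elements $w$. Let $\mathcal C_{w,F}$ be the set of points with these data.

Choose a linear form $y$ on $\h$ which is nonzero on each $w\xi$, and put
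\[
z=y+u_++u_- .
\]
At each point of $\mathcal C$, at most one of the three summands has absolute value $1$. Moreover $\bar h$ lies on one of the lines $\C w\xi$. So the reductions of $u_\pm$ and of the coordinates of $h$ are integral over $\C[\bar z]$. By (A2), $z$ is a finite map from $\mathcal C$ to the unit disc. Now $\mathcal C$ is cut out by $n-1$ equations in an affinoid subdomain of $\Y$. It is therefore Cohen--Macaulay of pure dimension one, or empty, and $z$ is flat.

The locus $|z|=1$ is the disjoint union of $\{|u_+|=1\}$, $\{|u_-|=1\}$ and the $\mathcal C_{w,F}$. Each of these is a union of connected components, by (A1). By (A4), $z$ has degree $d(\mu_\pm)$ on the first two, and there $u\sim(\varpi^{-a}z)^{\pm1}$. Let $d_{w,F}$ be its degree on $\mathcal C_{w,F}$. On that piece Lemma~\ref{l:levi}(2), with $\eta=\xi$, and Lemma~\ref{l:flat} give $u\sim z^{m_F}$.

Taking the product of $u$ over the fibers of $z$, we see that its norm satisfies
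\[
\operatorname{Nm}(u)\sim\varpi^{c}z^{k}\ \text{ on }|z|=1,\qquad k=d(\mu_+)-d(\mu_-)+\sum_{w,F}m_Fd_{w,F},
\]
for some $c\in\R$. But $\operatorname{Nm}(u)$ is a unit on the whole disc, so its leading term is constant. Hence $k=0$, that is,
\begin{equation}\label{e:jump}
d(\mu_-)-d(\mu_+)=\sum_{w,F}m_Fd_{w,F}.
\end{equation}

\vskip.2cm
\noindent{\bf The degrees $d_{w,F}$.}
By (A4), $d_{w,F}$ is the length of the fiber $y=y(w\xi)$ in $\mathcal C_{w,F}$. Apply Lemma~\ref{l:local} to $wF$, with $h_0=w\xi$ and $\h'=\ker y$, and with the projection obtained from $\chi$ by conjugation. For small $\delta$ this finite fiber lies in $\Y'$. Let $\U\subseteq\Y'$ be the locus where
\[
\log|q'|=w(\mu_0-\varphi-2\delta\rho_L).
\]
By Lemmas~\ref{l:tau} and~\ref{l:local}, this is exactly where the Cartan projection for the centralizer of $w\xi$ equals $w\mu_0$. Our fiber is thus a fiber of the map on $\U$ given by the $q_\eta$, for $\eta$ in a basis of $X_*\cap\theta^\perp$.

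For small $\delta$ the displayed point is a strictly dominant regular value of $\Phi_\delta$. By induction, $q'$ is finite of degree $|W_L|\,r_F$ on $\U$. The elements $w\eta$ form a basis of $X_*/\Z w\xi$, because $\pair\theta\xi=1$. By Lemmas~\ref{l:levi} and~\ref{l:local}, we have $q_\eta\sim q'_{w\eta}$ on $\U$, up to a fixed power of $\varpi$. So (A4) gives $d_{w,F}=|W_L|\,r_F$.

By \eqref{e:jump} and Lemma~\ref{l:classical}, the functions $d$ and $|W|\,r$ have the same jump at $\mu_0$. Both vanish outside a compact set. A general path in the open chamber crosses one wall at a time, so $d=|W|\,r$. This proves (2).

\vskip.2cm
\noindent{\bf The polytope.}
By \eqref{e:boundary}, it remains to compare $\kappa(\Y)$ and $\Delta(X)$ at a dominant regular value $\mu$.

If $\mu\in\Delta(X)$, then $\Phi(X)$ contains a neighborhood of $\mu$. So $\mu$ is a limit of strictly dominant regular values with $r>0$. These lie in $\kappa(\Y)$ by (2), and hence so does $\mu$.

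Conversely suppose that $\mu\in\kappa(\Y)$. The conditions in Lemma~\ref{l:tau}(2) define an affinoid subdomain $\U_\epsilon\subseteq\Y$, which is nonempty by Lemma~\ref{l:tau}(1). On it $\mu\le\kappa\le\mu_\epsilon$, so for small $\epsilon$ it misses $\partial\Y$. By (A2) and (A3), the map $(\tau_{\xi_i})_i$ from $\U_\epsilon$ to the corresponding product of discs and circles is finite and surjective. In particular there is a point with $\log|q|=\mu_\epsilon$. Thus $r(\mu_\epsilon)>0$ and $\mu_\epsilon\in\Delta(X)$. Letting $\epsilon\to0$ gives $\mu\in\Delta(X)$.
\end{proof}

\section{Branching cones}

\subsection{}
Let $G\to\hat G$ be a homomorphism of connected reductive groups, compatible with the compact forms and maximal tori. Its {\it branching cone} is the set of dominant pairs $(\lambda,\mu)$ such that $\mu$ lies in the image of the coadjoint $\hat G_c$-orbit of $\lambda$. It is closed. Put $\hat J_\h=\hat J\times_{\hat\h}\h$.

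Condition (M3) for $\hat G$ implies (M3) for $G$ after pulling back to $\h$. Indeed the root subgroup $SL_2$ of $\alpha$ centralizes $\ker\alpha$. So the image of $\alpha^\vee$ is an integer combination of coroots of $\hat G$ whose roots vanish on $\ker\alpha$. By Lemma~\ref{l:flat}, applied to the smallest flat containing the image of $\h$, condition (M2) also pulls back. Hence a model for $\hat G$ pulls back to a model for $G$.

The torus part of the universal element of $\hat J$ satisfies (M3). This is because $\hat J$ is smooth over $\hat\h$, and the torus part of an element fixing $x_h$ is central in the centralizer of $h$. So Lemma~\ref{l:b} gives a unique morphism
\[
\pi:\hat J_\h\to J
\]
over $\h$ which induces the dual map $\hat T^\vee\to T^\vee$ on torus parts. By uniqueness, $\pi$ is a homomorphism on each fiber, commutes with the scaling \eqref{e:scale}, and takes the element $\hat b$ of a model to the element $b$ of its pullback.

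\begin{thm}\label{t:branch}
The branching cone of $G\to\hat G$ is
\[
\big\{\big(\kappa(\hat b),\kappa(\pi(\hat b))\big)\ \big|\ (\hat b,h)\in\hat J_\h(\Lambda),\ h\in\h(\Lambda_0)\big\}.
\]
\end{thm}

We need to know that the flag varieties fill up $J$. This is the content of the main theorem of \cite{Rie} for $G/B$. We give a proof in terms of Seidel elements, which avoids a comparison of conventions.

\begin{lem}\label{l:leaf}
Let $(b,h)\in J(\Lambda)$, with $h\in\h(\Lambda_0)$ and $\lambda=\kappa(b)$ strictly dominant. Then $(b,h)$ is the image of a point of a model of the coadjoint orbit of $\lambda$.
\end{lem}

\begin{proof}
We have $H_2^G(G/B,\Z)=X_*$. Give the class $\sigma$ the weight $\sigma(t)\inv$, where $t\in T^\vee$ is a variable, and give this weight the degree $\pair{2\rho}\sigma$. Since $G/B$ is Fano, the quantum products and Seidel elements are finite sums. The $S_\eta$ have degree zero. We obtain a scheme $\mathcal Z$, finite and flat over $\h\times T^\vee$, with a map to $J$. For $t\in T^\vee(\Lambda)$ with $\log|t|$ strictly dominant, it gives a model of the orbit of $\log|t|$, by Proposition~\ref{p:model}.

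The function $\tau_\xi/\xi(t)$ on $\mathcal Z$ has degree zero, by \eqref{e:scale}. On each of these models it has absolute value $1$, by Theorem~\ref{t:main} and Lemma~\ref{l:tau}. So the coefficients of its characteristic polynomial involve only those $\sigma(t)\inv$ for which $\sigma$ is a nonnegative combination of simple coroots. Having degree zero, they are constant. Thus on any irreducible component of $\mathcal Z$ we have $q=ct$, for some $c\in T^\vee$.

This component is therefore finite over the open subset of $J$ where $q$ is defined. Both are irreducible of dimension $2n$, so the map is onto. A preimage of $(b,h)$ has $\log|t|=\log|q(b)|=\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:branch}]
Take a model of the $\hat G_c$-orbit of $\lambda$. By Theorem~\ref{t:main} for $\hat G$, all its points have $\kappa(\hat b)=\lambda$. By Theorem~\ref{t:main} for its pullback to $G$, the values of $\kappa(\pi(\hat b))$ are exactly the $\mu$ with $(\lambda,\mu)$ in the cone. So every point of the cone is attained. With Lemma~\ref{l:leaf}, this also proves the opposite inclusion when $\kappa(\hat b)$ is strictly dominant.

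Now let $\lambda=\kappa(\hat b)$ be arbitrary, and take a strictly dominant cocharacter $\xi$ of $\hat T$. Let $E\ne0$ be the reduction of $\varpi^{\pair\lambda\xi}\hat b$ on $V(\xi)$. Both $E$ and its transpose take extremal vectors to extremal vectors or to zero.

The identity component of the fiber $\hat J_{\bar h}$ is solvable, so the closure of each of its orbits on extremal lines contains a fixed line. By Lemma~\ref{l:eigen} it can therefore move any extremal covector to one which is nonzero on $v^+$. Applying this to an extremal covector in the image of the transpose of $E$, we find $c'\in\hat J_{\bar h}$ with $Ec'\cdot v^+\ne0$. The same argument in $V(\xi)$ gives $c\in\hat J_{\bar h}$ with $\pair{cEc'\cdot v^+}{v^-}\ne0$.

Lift $c$ and $c'$ to $\Lambda_0$-points over $h$, using smoothness. Replacing $\hat b$ by $c\hat bc'$ changes neither Cartan projection, and achieves $|\tau_\xi(\hat b)|=\|\hat b\|_\xi$. As $\xi$ is strictly dominant, this means that $\log|q(\hat b)|=\lambda$.

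Finally replace $h$ by $\varpi^\epsilon h$ and conjugate $\hat b$ by $\hat\rho(\varpi^\epsilon)$. By Lemma~\ref{l:tau}, the first projection becomes the strictly dominant element $\lambda+2\epsilon\hat\rho$. The second changes by $O(\epsilon)$. Since the cone is closed, the theorem follows.
\end{proof}

\subsection{}
For the diagonal embedding $G\to G\times G$, the map $\pi$ is multiplication.

\begin{cor}
The coadjoint orbit of $\mu$ lies in the sum of the orbits of $\lambda_1$ and $\lambda_2$ if and only if there are $h\in\h(\Lambda_0)$ and $b_1,b_2\in B^\vee_-(\Lambda)$ fixing $x_h$, with $\kappa(b_i)=\lambda_i$ and $\kappa(b_1b_2)=\mu$. Such elements commute, since $x_h$ is regular.\qed
\end{cor}

\section{Partial traces and elementary divisors}

We end by making Theorem~\ref{t:branch} explicit for the map $GL_k\times GL_l\to GL_{kl}$. Let $g\in\Lambda_0[z]$ be monic. Say that $p\in\Lambda[z]$ has {\it exponents $\lambda$ modulo $g$} if multiplication by $p$ on $\Lambda[z]/(g)$ has elementary divisors $\varpi^{\lambda_i}$, with respect to the lattice $\Lambda_0[z]/(g)$.

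\begin{cor}\label{c:marginal}
For $\lambda\in\R^{kl}$, $\mu\in\R^k$ and $\nu\in\R^l$ the following are equivalent.
\begin{enumerate}
\item There is a Hermitian operator on $\C^k\otimes\C^l$ with eigenvalues $\lambda$, whose two partial traces have eigenvalues $\mu$ and $\nu$.
\item There are $a_1,\dots,a_k,c_1,\dots,c_l\in\Lambda_0$ and $p\in\Lambda[z]$ such that
\[
\begin{array}{lll}
p(z)&\text{has exponents $\lambda$ modulo}&\prod_{i,j}(z-a_i-c_j),\\[2pt]
\prod_jp(z+c_j)&\text{has exponents $\mu$ modulo}&\prod_i(z-a_i),\\[2pt]
\prod_ip(z+a_i)&\text{has exponents $\nu$ modulo}&\prod_j(z-c_j).
\end{array}
\]
\end{enumerate}
\end{cor}

\begin{proof}
Use the trace form. For $h=(a_1,\dots,a_k)$, the operator $z=-x_h$ makes $\Lambda_0^k$ into the cyclic module $\Lambda_0[z]/(\prod(z-a_i))$. The fiber of $J$ consists of the invertible operators $p(z)$, and the torus part of $p(z)$ is $(p(a_i))_i$. Its Cartan projection lists the negatives of its exponents.

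The weights of $\C^k\otimes\C^l$ are the $a_i+c_j$, and the dual map of tori sends $(s_{ij})$ to $\big((\prod_js_{ij})_i,(\prod_is_{ij})_j\big)$. The two products in (2) define a morphism $\hat J_\h\to J$ with this effect on torus parts, so they give $\pi$. On the compact side, restriction to the two factors is given by the partial traces. Since (1) is unchanged when all signs are reversed, the corollary follows from Theorem~\ref{t:branch}.
\end{proof}

For instance take $p=z$, with all $a_i+c_j\ne0$. Its cokernel is a cyclic $\Lambda_0$-module, so at most one $\lambda_i$ is nonzero. The other two cokernels are both isomorphic to
\[
\Lambda_0[z]\Big/\Big(\prod_i(z-a_i),\ \prod_j(z+c_j)\Big).
\]
This is the mirror of the fact that the two partial traces of an operator of rank one have the same nonzero eigenvalues.

\end{document}
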